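\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hf}{\mathrm{H}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Sturm bound for modular signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two distinct primitive cusp forms with trivial Nebentypus have Hecke eigenvalues of strictly opposite signs at some integer which is at most about the square root of their Rankin--Selberg conductor. For forms of the same weight $k$ and level $N$ the bound is $(kN)^{1+\eps}$, so that Sturm's bound essentially survives when only the signs of the coefficients are known. This answers a question of Kowalski, Lau, Soundararajan and Wu. We also find opposite signs at a \emph{prime} of size at most about the conductor, for tempered self-dual cusp forms of any degree.
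\end{abstract}

\maketitle

\section{Introduction}

By Sturm's bound \cite{St}, a modular form of weight $k$ for $\Gamma_0(N)$ is determined by its Fourier coefficients of index at most $k[SL(2,\Z):\Gamma_0(N)]/12$. For primitive forms much less information suffices. Kowalski, Lau, Soundararajan and Wu \cite{KLSW} proved that such a form is determined by the \emph{signs} of its Hecke eigenvalues, even if $0$ is allowed to have both signs, and Matom\"aki \cite{Ma} showed that a sizeable proportion of the primes may be ignored. These results do not say how many signs are needed. Three quantitative questions arise from \cite{KLSW}:
\begin{itemize}
\item How large is the first $n$ at which two primitive forms have eigenvalues of opposite signs, uniformly in both forms? (This is asked in \cite[\S1.4]{KLSW}.)
\item How large is the first \emph{prime} with this property?
\item How large is the first prime at which a single form has a negative eigenvalue?
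\end{itemize}

The three questions share a difficulty. One wants to play the cancellation in a sum of coefficients against the fact that its terms are non-negative, but in a short initial range nearly all the terms might be zero or tiny. The usual remedy is to estimate a second moment, which brings in an $L$-function of much larger conductor. We give two arguments which need no second moment.

We use the following notation. A \emph{primitive form} is a normalized cuspidal newform with trivial Nebentypus, either holomorphic or a Maass form, and $\Hf_k^*(N)$ is the set of holomorphic ones of weight $k$ and level $N$. The normalized Hecke eigenvalues $\lambda_f(n)$ are real and multiplicative, and for $p\nmid N$ we have
\begin{equation}\label{hecke}
\lambda_f(p^2)=\lambda_f(p)^2-1,\qquad
\lambda_f(p^4)=\lambda_f(p)^4-3\lambda_f(p)^2+1 .
\end{equation}
Each $L$-function below is the Rankin--Selberg convolution of two distinct self-dual cusp forms. We write it as
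$$
L(s)=\sum_{n\ge1}\frac{b(n)}{n^s}=\prod_pL_p(s),\qquad
L_p(s)=\prod_{j=1}^d(1-\alpha_{j,p}p^{-s})^{-1},
$$
with conductor $q$ and gamma factor $\gamma(s)=\prod_{j\le d}\Gamma_\R(s+\mu_j)$, where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. The multisets $\{\alpha_{j,p}\}$ and $\{\mu_j\}$ are stable under complex conjugation. The function $\Lambda(s)=q^{s/2}\gamma(s)L(s)$ is entire and bounded in vertical strips, and $\Lambda(s)=\pm\Lambda(1-s)$ (see \cite[Ch.~5]{IK}). The analytic conductor is
$$
C=qC_\infty,\qquad C_\infty=\prod_{j\le d}(|\mu_j|+3).
$$
Finally, $\tau(n)$ and $\omega(n)$ count the divisors and the prime divisors of $n$.

\subsection{The first pair of opposite signs}

Let $f_1\ne f_2$ be primitive forms of levels $N_1$ and $N_2$, and let $M=[N_1,N_2]$. We denote by $n_{f_1,f_2}$ the least $n$ with $(n,M)=1$ and
$$
\lambda_{f_1}(n)\lambda_{f_2}(n)<0 .
$$
Gun, Kumar and Paul \cite{GKP} studied this problem for holomorphic forms of squarefree level. They find opposite signs at a prime or the square of a prime, with a bound containing a term $\exp(c\log^2Q)$, where $Q$ measures the two conductors. See also \cite{LLW}, and \cite{KS} for Maass forms. Liu, Qu and Wu \cite{LQW} proved that a cuspidal $L$-function with real coefficients has a negative coefficient of index $\ll C^{1+\eps}$. When $f_1\times f_2$ is cuspidal on $GL(4)$, and leaving aside the ramified primes, this gives the exponent $1+\eps$ in our problem. We know of no better uniform exponent in the literature. Our main result halves it.

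\begin{theorem}\label{th-main}
Let $f_1\neq f_2$ be primitive forms, and let $C$ be the analytic conductor of $L(f_1\times f_2,s)$. For every $\eps>0$ we have
$$
n_{f_1,f_2}\ll C^{1/2+\eps}M^{\eps},
$$
where the implied constant depends only on $\eps$.
\end{theorem}

The levels are arbitrary, CM forms and quadratic twists are allowed, and the Ramanujan conjecture is not assumed for Maass forms. We have $q\mid M^2$ by the appendix of Bushnell and Henniart to \cite{BTZ}. For holomorphic forms we also have $C_\infty\asymp(k_1+k_2)^2(1+|k_1-k_2|)^2$, and therefore:

\begin{corollary}\label{cor-sturm}
For distinct $f_1\in\Hf_{k_1}^*(N_1)$ and $f_2\in\Hf_{k_2}^*(N_2)$,
$$
n_{f_1,f_2}\ll_\eps\big(M(k_1+k_2)(1+|k_1-k_2|)\big)^{1+\eps}.
$$
In particular, a form is determined within $\Hf_k^*(N)$ by the signs of its first $O_\eps((kN)^{1+\eps})$ coefficients.
\end{corollary}

For squarefree level, the loss compared with Sturm's bound is only logarithmic.

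\begin{theorem}\label{th-log}
Let $N$ be squarefree and let $f_1\ne f_2$ be in $\Hf_k^*(N)$. Then $\lambda_{f_1}(n)\lambda_{f_2}(n)<0$ for some $n$, not necessarily coprime to $N$, with
$$
n\ll N(k+\log N)\log kN,
$$
where the implied constant is absolute. In level one, $n\ll k\log k$.
\end{theorem}

\subsection{Opposite signs at a prime}

The proof of Theorem~\ref{th-main} relies on squares, and a different argument is needed when only the signs at primes are known. Under the Riemann Hypothesis for suitable convolutions, two non-isogenous elliptic curves without CM have traces of opposite signs at a prime $\ll(\log N_1N_2)^2$; see \cite{CPS}, which refines work of Bucur and Kedlaya. Unconditionally, log-free zero density estimates give polynomial bounds for problems of this type, with large or unspecified exponents \cite{LT}. We show that for tempered forms the exponent $1+\eps$ of \cite{LQW} is valid at primes.

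\begin{theorem}\label{th-prime}
Let $\pi_1\not\simeq\pi_2$ be self-dual cuspidal automorphic representations of $GL(d_1)$ and $GL(d_2)$ over $\Q$, tempered at all places. Let $C$ be the analytic conductor of $L(\pi_1\times\pi_2,s)$, and let $M\ge1$ be divisible by every prime at which $\pi_1$ or $\pi_2$ ramifies. Then there is a prime $p\nmid M$ with
$$
\lambda_{\pi_1}(p)\lambda_{\pi_2}(p)<0,\qquad p\ll C^{1+\eps}M^\eps,
$$
where the implied constant depends only on $\eps$, $d_1$ and $d_2$.
\end{theorem}

Taking for $\pi_2$ the trivial character, we obtain a bound for the first negative prime coefficient of $\pi_1$. For holomorphic forms temperedness is known, and we get:

\begin{corollary}
Distinct forms $f_1\in\Hf_{k_1}^*(N_1)$ and $f_2\in\Hf_{k_2}^*(N_2)$ have eigenvalues of strictly opposite signs at a prime $p\nmid M=[N_1,N_2]$ with
$$
p\ll_\eps\big(M(k_1+k_2)(1+|k_1-k_2|)\big)^{2+\eps}.
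$$
For two non-isogenous elliptic curves over $\Q$, this reads $p\ll_\eps M^{2+\eps}$.
\end{corollary}

\subsection{The first negative trace of Frobenius}

For a single $f\in\Hf_k^*(N)$, comparing the convexity bounds for $L(f,s)$ and $L(f\times f,s)$ gives a prime $p\ll(kN)^{1+\eps}$ with $\lambda_f(p)<0$; see \cite{ADGR} for explicit results of this kind. For elliptic curves we halve the exponent, using the following statement.

\smallskip
\noindent(Z) \emph{There is $\vartheta<1$ such that no Dedekind zeta function has a zero with $\Re s>\vartheta$.}
\smallskip

This is part of the main theorem of the recent preprint \cite{Liu}, where $\vartheta=7/8$ is admissible; that paper builds on \cite{OAI} and on work of Cureton and Thorner. Since these are preprints, we keep (Z) as a hypothesis. It is used only in the next theorem.

\begin{theorem}\label{th-ell}
Assume \emph{(Z)}. Every elliptic curve $E/\Q$ of conductor $N$ has a prime $p\nmid N$ with $|E(\F_p)|>p+1$ and
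$$
p\ll N^{1/2+\eps},
$$
where the implied constant depends only on $\eps$ and $\vartheta$.
\end{theorem}

\subsection{Further remarks and problems}

The true order of all these quantities is expected to be a power of the logarithm of the conductor, and we are far from that. We do not improve Matom\"aki's bound $(k^2N)^{3/8}$ for the first negative eigenvalue of one form. We also do not settle the question in \cite{KLSW} whether the bound $(k^2N)^{9/20}$ holds at primes, even for elliptic curves.

There is a concrete obstacle to lowering the exponent in Corollary~\ref{cor-sturm}. If two forms in $\Hf_k^*(N)$ both had $\lambda(p)=0$ for all $p\le y$ not dividing $N$, their eigenvalues would agree at all $n\le y$ coprime to $N$. The convexity bound for the symmetric square excludes this only for $y\ge(kN)^{1+\eps}$.

\section{Proof of Theorem \ref{th-main}}

Put $a(n)=\lambda_{f_1}(n)\lambda_{f_2}(n)$ if $(n,M)=1$, and $a(n)=0$ otherwise. Then
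\begin{equation}\label{factor}
L(s)=\zeta(2s)B(s)\sum_{n\ge1}\frac{a(n)}{n^s},\qquad
B(s)=\prod_{p\mid M}(1-p^{-2s})L_p(s).
\end{equation}
The root number of $L(s)$ is $+1$, because both forms are of symplectic type (\cite[Th.~1.5.3(b)]{Ar}; see also \cite{La}). The bound $7/64$ of Kim and Sarnak, which holds at all places \cite{BB}, gives
\begin{equation}\label{ks}
|\alpha_{j,p}|\le p^{7/32},\qquad \Re\mu_j\ge-7/32,\qquad a(n)\ll\sqrt n .
\end{equation}

The idea is as follows. The function $(2s-1)\Lambda(s)$ is odd about $s=1/2$, and this yields a linear relation of length about $\sqrt C$ among the $a(n)$. Normally the zero of $2s-1$ would force the weights in such a relation to change sign. Here it is cancelled by the pole of $\zeta(2s)$, and the weights are essentially positive. So a very weak lower bound for the $a(n)$ will be enough.

Fix $0<\eta\le1/8$, and let $T\ge CM$ be large in terms of $\eta$. In this section implied constants may depend on $\eta$, and $o(1)$ tends to $0$ as $T\to\infty$, uniformly in the forms. Set
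$$
A=\eta^2\log T,\qquad X=\sqrt C,\qquad x=Xe^{-A/3},\qquad y=XT^{4\eta}\le T .
$$
The function
$$
\Phi(z)=2z\zeta(1+2z)\cdot B(\tfrac12+z)\cdot C_\infty^{-z/2}\frac{\gamma(\frac12+z)}{\gamma(\frac12)}
$$
is holomorphic for $\Re z\ge-1/4$ by \eqref{ks}. For real $u$ we define
$$
K(u)=\frac1{2\pi i}\int_{(2)}\Phi(z)e^{Az^2-uz}\,dz .
$$
The entire function $2z\Lambda(\frac12+z)e^{Az^2}$ is odd. Its integral over $\Re z=0$ therefore vanishes, and so does its integral over $\Re z=2$. Inserting \eqref{factor}, we obtain
\begin{equation}\label{identity}
\sum_{n\ge1}\frac{a(n)}{\sqrt n}K\Big(\log\frac nX\Big)=0 .
\end{equation}

We need two lemmas, whose proofs are given at the end of the section.

\begin{lemma}\label{lm-kernel}
\emph{(1)} For $-1/4\le\beta\le4/\eta$ and all real $u$, we have
$$
|K(u)|\le T^{o(1)}e^{A\beta^2-\beta u}.
$$
\emph{(2)} For $-A/3\le u\le4A/\eta$, we have $K(u)>0$ and
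$$
K(u)=T^{o(1)}e^{-u^2/4A}.
$$
\end{lemma}

\begin{lemma}\label{lm-growth}
Suppose that $a(n)\ge0$ for all $n\le X$. Then
$$
\sum_{X/16<n\le X}\frac{a(n)}{\sqrt n}\ge T^{-o(1)}U,
\qquad\text{where}\quad U=\sum_{n<x}\frac{a(n)}{\sqrt n}.
$$
\end{lemma}

Assume now that $a(n)\ge0$ for all $n\le y$. Let $V$ be the part of the sum \eqref{identity} with $x\le n\le y$. Since $\log(y/X)=4A/\eta$, all terms of $V$ are non-negative by Lemma~\ref{lm-kernel}(2).

For $n>y$ we take $\beta=2/\eta$ in Lemma~\ref{lm-kernel}(1) and find
$$
|K(\log(n/X))|\le T^{-4+o(1)}(y/n)^{2/\eta}.
$$
By \eqref{ks}, these terms contribute at most $T^{-3+o(1)}$. For $n<x$ we take $\beta=-1/6$ and find $|K(\log(n/X))|\le T^{o(1)}e^{-A/36}$. Thus \eqref{identity} gives
\begin{equation}\label{upper}
V\le T^{o(1)}\big(e^{-A/36}U+T^{-3}\big).
\end{equation}

If $x>1$, then $U\ge a(1)=1$. The terms with $X/16<n\le X$ give $V\ge T^{-o(1)}U$ by the two lemmas. This contradicts \eqref{upper}, since $e^{-A/36}=T^{-\eta^2/36}$. If $x\le1$, then $U=0$, while the term $n=1$ gives $V\ge T^{-o(1)}e^{-A/36}$. This again contradicts \eqref{upper}.

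Hence $n_{f_1,f_2}\le C^{1/2}T^{4\eta}$ for $T=\max(CM,T_0(\eta))$ with a suitable $T_0(\eta)$, and Theorem~\ref{th-main} follows.

\begin{proof}[Proof of Lemma~\ref{lm-kernel}]
Write $z=\beta+it$ with $-1/4\le\beta\le4/\eta$. We claim that
\begin{equation}\label{phi1}
\Phi(\beta)>0,\qquad \Phi(\beta)=T^{o(1)},\qquad |\Phi(z)|\le T^{o(1)}e^{O(t^2)},
\end{equation}
and that for $|t|\le1$ we have
\begin{equation}\label{phi2}
\Phi(z)\neq0,\qquad \frac{\Phi'}{\Phi}(z)=o(A),\qquad\Big(\frac{\Phi'}{\Phi}\Big)'(z)=o(A).
\end{equation}
It suffices to check these properties for each of the three factors of $\Phi$.

The factor $2z\zeta(1+2z)$ is a fixed entire function of polynomial growth in the strip. It is positive for real $z\ge-1/4$, and it has no zeros in the strip with $|t|\le1$.

The factor $B(\frac12+z)$ is positive for real $z$. By \eqref{ks}, its logarithm and the first two derivatives of its logarithm are
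$$
\ll\sum_{p\mid M}(\log p)^2p^{-1/32}\ll\omega(M)=o(\log T).
$$

Let $g(z)$ be the third factor. It is real for real $z$, it does not vanish, and $g(0)=1$. The arguments $w=(\frac12+z+\mu_j)/2$ of the gamma functions satisfy $\Re w\ge1/64$. In that half-plane,
$$
\frac{\Gamma'}{\Gamma}(w)=\log(|w|+1)+O(1),\qquad\Big(\frac{\Gamma'}{\Gamma}\Big)'(w)\ll1 .
$$
By the definition of $C_\infty$ we get $g'/g\ll\log(|t|+2)$ and $(g'/g)'\ll1$. This proves the claim.

Part (1) follows from \eqref{phi1} on moving the contour to $\Re z=\beta$.

For Part (2), the real function $2A\beta+(\Phi'/\Phi)(\beta)-u$ is negative at $\beta=-1/4$ and positive at $\beta=4/\eta$. We move the contour to a zero $\beta$ of this function; by \eqref{phi2} it satisfies $\beta=u/2A+o(1)$. For $|t|\le1$, Taylor's formula and \eqref{phi2} give
$$
\Phi(z)e^{Az^2-uz}=\Phi(\beta)e^{A\beta^2-u\beta}\exp\big(-(1+o(1))At^2\big),
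$$
with a complex $o(1)$ which is uniform in $t$. The integral of the last factor over $|t|\le1$ is $(1+o(1))\sqrt{\pi/A}$. By \eqref{phi1}, the range $|t|>1$ contributes at most $T^{o(1)}e^{-A/2}$ times $\Phi(\beta)e^{A\beta^2-u\beta}$. Therefore
$$
K(u)=(1+o(1))\frac{\Phi(\beta)}{2\sqrt{\pi A}}e^{A\beta^2-u\beta}.
$$
Since $K(u)$ is real and $A\beta^2-u\beta=-u^2/4A+o(A)$, Part (2) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm-growth}]
As in \cite{IKS} and \cite{KLSW}, we use the Hecke relations at small prime powers.\footnote{\ A related non-vanishing statement for exponents up to $4$ appears in \cite[\S7]{GKP}.} We claim that if $p\nmid M$ and $p^4\le X$, then
\begin{equation}\label{dich}
\max\big(a(p),a(p^2)\big)\ge1/10 .
\end{equation}
Put $v_i=\lambda_{f_i}(p)^2$, with $v_1\le v_2$ say, and suppose that \eqref{dich} fails. Then $v_1\le a(p)<1/10$. Next, $0\le(1-v_1)(1-v_2)<1/10$ gives $8/9<v_2\le1$. But then \eqref{hecke} shows that
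$$
a(p^4)=(v_1^2-3v_1+1)(v_2^2-3v_2+1)<0,
$$
contrary to the assumption.

Now let $n<x$ and $P=(X/n)^{1/4}$, so that $P\ge T^{\eta^2/12}$. There are $\gg P/\log T$ primes $p\nmid nM$ in $(P/2,P]$, and \eqref{dich} applies to each. If at least half of them satisfy $a(p)\ge1/10$, we consider the products $m$ of four distinct such primes. Otherwise at least half satisfy $a(p^2)\ge1/10$, and we consider $m=(pp')^2$ for distinct such primes $p,p'$. In both cases
$$
\sum_{\substack{X/16<mn\le X\\(m,n)=1}}\frac{a(m)}{\sqrt m}\gg\frac1{(\log T)^2},
$$
the sum being over $m$. We multiply by $a(n)/\sqrt n$ and sum over $n<x$. Each product $mn$ occurs at most $\tau(mn)\le T^{o(1)}$ times, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{th-log}}

In this case the weights can be made positive everywhere. For $v>0$, let
\begin{align*}
\psi(v)&=\frac1{2\pi i}\int_{(2)}(2s-1)\pi^{-s}\Gamma(s)\zeta(2s)v^s\,ds\\
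&=\sum_{m\ge1}\Big(\frac{2\pi m^2}{v}-1\Big)e^{-\pi m^2/v}
=\frac12-2\pi v^{3/2}\sum_{m\ge1}m^2e^{-\pi m^2v}.
\end{align*}
The last equality comes from applying $2v\frac{d}{dv}-1$ to the identity $\sum_{m\in\Z}e^{-\pi m^2/v}=\sqrt v\sum_{m\in\Z}e^{-\pi m^2v}$. The first series shows that $\psi(v)>0$ for $v\le1$. The second shows that $\psi(v)\ge\psi(1)>1/5$ for $v\ge1$. Together they also give $\psi(v)\ll e^{-1/v}$.

We set
$$
W(x)=\frac1{\Gamma(k-1)}\int_0^\infty\psi\Big(\frac t{4\pi x}\Big)t^{k-2}e^{-t}\,dt>0 .
$$
The range $t\ge4\pi$ shows that $W(x)\ge e^{-4\pi}/5$ for $x\le1$. For an upper bound we split the integral at $t_0=2k+\sqrt x$, which gives
$$
W(x)\ll e^{-x/t_0}+2^ke^{-t_0/2}\ll\exp\Big(-\min\Big(\frac x{8k},\frac{\sqrt x}4\Big)\Big).
$$
Let $y=cN(k+\log N)\log kN$, with $c$ a large absolute constant. It follows that $W(m/N)\ll m^{-3}$ for $m>y$, with an implied constant independent of $c$.

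Assume that $\lambda_{f_1}(n)\lambda_{f_2}(n)\ge0$ for all $n\le y$. For $p\mid N$ we have $\lambda_{f_i}(p)=\pm p^{-1/2}$, and so $\lambda_{f_1}(p)\lambda_{f_2}(p)=1/p$. The functional equation of Ogg and Li (\cite[Th.~6]{Ogg}, \cite[Th.~2.2]{Li}) then states that
$$
\Big(\frac N{4\pi^2}\Big)^s\Gamma(s)\Gamma(s+k-1)\zeta(2s)\prod_{p\mid N}(1+p^{-s})\sum_{n\ge1}\frac{\lambda_{f_1}(n)\lambda_{f_2}(n)}{n^s}
$$
is entire and invariant under $s\mapsto1-s$. It decays rapidly in vertical strips. Multiplying by $2s-1$ and integrating over $\Re s=2$, we find
\begin{equation}\label{exact}
\sum_{d\mid N}\sum_{n\ge1}\lambda_{f_1}(n)\lambda_{f_2}(n)W\Big(\frac{dn}N\Big)=0 .
\end{equation}
The terms with $dn\le y$ are non-negative, and the term $d=n=1$ is at least $e^{-4\pi}/5$. By Deligne's bound, the other terms contribute
$$
\ll\sum_{m>y}\tau(m)^3m^{-3}\ll1/y .
$$
This is a contradiction if $c$ is large enough, and Theorem~\ref{th-log} is proved.

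\begin{remark}
The positivity of $\psi$ is classical: up to a change of variable, $2\psi$ is the tail of the law of the maximum of a Brownian excursion \cite{BPY}. The identity \eqref{exact} expresses the orthogonality of $f_1$ and $f_2$. Formulas for the Petersson product as a rapidly convergent sum of coefficients are known (see \cite{Ne}); what matters here is that the weights are positive and that the sum has length about $kN$.
\end{remark}

\section{Signs at prime arguments}

We turn to Theorem~\ref{th-prime}. Now $L(s)=L(\pi_1\times\pi_2,s)$ has degree $d=d_1d_2$, with $|\alpha_{j,p}|\le1$ and $\Re\mu_j\ge0$. For $p\nmid M$ we have $b(p)=\lambda_{\pi_1}(p)\lambda_{\pi_2}(p)$. We first show that if the $b(p)$ are non-negative beyond $\sqrt C$, then they must be extremely small. We then show that the coefficients of an $L$-function cannot be so small beyond $C$.

Fix $0<\eta\le1/(4d)$ and let $T\ge CM$ be large. Implied constants and $o(1)$ may now depend on $\eta$ and $d$. Put $x_0=C^{1/2}T^\eta$ and
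$$
\Sigma(x)=\sum_{n\le x}\frac{|b(n)|}{\sqrt n},\qquad
S(x)=\sum_{\substack{n\le x\\(n,M)=1}}\mu^2(n)\frac{|b(n)|}{\sqrt n}.
$$
For $1\le x,z\le T^2$ we have
\begin{equation}\label{elem}
\Sigma(x)\le T^{o(1)}S(x),\qquad S(x)S(z)\le T^{o(1)}S(xz).
\end{equation}
Indeed, $|b(n)|\le T^{o(1)}$ for $n\le T^4$. For the first inequality, write $n=n_1n_2n_3$ with pairwise coprime factors, where $n_1$ is the part of $n$ composed of primes dividing $M$, $n_2$ is squarefull and $n_3$ is squarefree. Then use $\sum n_1^{-1/2}\le e^{O(\omega(M))}$ and $\sum_{n_2\le x}n_2^{-1/2}\ll\log T$. For the second, let $m$ and $n$ be squarefree, and put $e=(m,n)$ and $h=mn/e^2$. Then $h$ is squarefree and
$$
\frac{|b(m)b(n)|}{\sqrt{mn}}=\frac{b(e)^2}{e}\cdot\frac{|b(h)|}{\sqrt h},
$$
and each pair $(e,h)$ arises at most $\tau(h)$ times.

The following proposition is the main tool. It may be seen as a finite form of Landau's theorem on series with non-negative coefficients. The use of the second inequality in \eqref{elem} to make a bound improve itself goes back to Iwaniec \cite{Iw}.

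\begin{proposition}\label{pr-small}
Let $1\le z\le T$, and suppose that $b(p)\ge0$ for all primes $p\le2x_0z$ with $p\nmid M$. Then
$$
S(x_0z)\le T^{o(1)}S(x_0)\qquad\text{and}\qquad S(z)\le T^{o(1)} .
$$
\end{proposition}

\begin{proof}
By the approximate functional equation \cite[Th.~5.3, Prop.~5.4]{IK}, for every fixed $J\ge2$ we have
$$
L(\tfrac12+it)\ll\sum_{n\ge1}\frac{|b(n)|}{\sqrt n}\Big(1+\frac n{C^{1/2}(|t|+3)^{d/2}}\Big)^{-J}.
$$
If $J\ge2/\eta$, the terms $n>x_0$ contribute $O((|t|+3)^{dJ/2})$. Since $S(x_0)\ge1$, it follows from \eqref{elem} that
\begin{equation}\label{afe}
|L(\tfrac12+it)|\le T^{o(1)}(|t|+3)^{dJ/2}S(x_0).
\end{equation}

Consider the Dirichlet polynomial
$$
H(s)=\prod_{p\mid M}L_p(s)^{-1}\prod_{\substack{p\le2x_0z\\p\nmid M}}\big(1+b(p)p^{-s}\big)L_p(s)^{-1}.
$$
On $\Re s=1/2$, each factor of the second product is $1+O(1/p)$, so $|H(s)|\le T^{o(1)}$ there. For $n\le2x_0z$, the $n$-th coefficient of $L(s)H(s)$ is $\mu^2(n)b(n)\ge0$ if $(n,M)=1$, and is $0$ otherwise.

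Fix a smooth $\phi\ge0$, supported in $[1/4,2]$ and equal to $1$ on $[1/2,1]$, and let $\hat\phi$ be its Mellin transform. For $1\le x\le x_0z$, positivity and Mellin inversion give
$$
S(x)-S(x/2)\le\frac1{2\pi}\int_\R L(\tfrac12+it)H(\tfrac12+it)\hat\phi(it)x^{it}\,dt .
$$
By \eqref{afe}, the right-hand side is at most $T^{o(1)}S(x_0)$. Summing over dyadic ranges proves the first assertion. Together with \eqref{elem}, it gives
$$
S(z)S(x_0)\le T^{o(1)}S(x_0z)\le T^{o(1)}S(x_0),
$$
and we divide by $S(x_0)$.
\end{proof}

In the other direction, we have a lower bound which makes no assumption on signs.

\begin{lemma}\label{lm-lower}
Let $r\nmid M$ be a prime in $[T^\eta,2T^\eta]$. Then
$$
\Sigma(Cr^dT^\eta)\gg\sqrt r .
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th-prime}]
Such a prime $r$ exists for large $T$, since $M\le T$. Take $z=C^{1/2}r^d$, so that $x_0\le z\le T$ and $x_0z=Cr^dT^\eta$. Suppose that $b(p)\ge0$ for all $p\le2x_0z$ with $p\nmid M$. Then \eqref{elem} and Proposition~\ref{pr-small} give
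$$
\Sigma(x_0z)\le T^{o(1)}S(x_0)\le T^{o(1)}S(z)\le T^{o(1)},
$$
which contradicts Lemma~\ref{lm-lower}. So $b(p)<0$ for some $p\ll CT^{(d+1)\eta}$ with $p\nmid M$. We conclude by taking $T=\max(CM,T_0(\eta,d))$ with $\eta$ small.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm-lower}]
We use twists and hyper-Kloosterman sums, in the manner of Duke and Iwaniec \cite{DI} and of Luo, Rudnick and Sarnak \cite{LRS}. Let $\chi$ be an even primitive character modulo $r$, with Gauss sum $G(\chi)$. The series $L(s,\chi)=\sum b(n)\chi(n)n^{-s}$ is the convolution of $\pi_1\otimes\chi$ with $\pi_2$. It is entire, because only the first of these representations is ramified at $r$. Its functional equation is
$$
L(\tfrac12-s,\chi)=w_\chi(qr^d)^s\frac{\gamma(\frac12+s)}{\gamma(\frac12-s)}L(\tfrac12+s,\bar\chi),
\qquad w_\chi=w\chi(q)\frac{G(\chi)^d}{r^{d/2}},
$$
where $|w|=1$ and $w$ does not depend on $\chi$.

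With $\phi$ as above we have $\sum_nb(n)\chi(n)n^{-1/2}\phi(n)=1$. Mellin inversion and the functional equation turn this into
\begin{equation}\label{voronoi}
1=w_\chi\sum_{n\ge1}\frac{b(n)\bar\chi(n)}{\sqrt n}\Psi\Big(\frac n{qr^d}\Big),
\end{equation}
where
$$
\Psi(x)=\frac1{2\pi i}\int_{(1)}\frac{\gamma(\frac12+s)}{\gamma(\frac12-s)}\hat\phi(-s)x^{-s}\,ds .
$$
The quotient of gamma factors is holomorphic for $\Re s\ge0$ and has modulus $1$ on $\Re s=0$. At $s=J+it$, with $J$ a positive integer, it is $\ll_JC_\infty^J(|t|+3)^{dJ}$ by the recurrence for $\Gamma$. Hence
$$
\Psi\Big(\frac n{qr^d}\Big)\ll_J\min\Big(1,\Big(\frac{Cr^d}{n}\Big)^{J}\Big).
$$

For $r\nmid n$, orthogonality gives
$$
\sum_{\chi(-1)=1}\chi(q)\bar\chi(n)G(\chi)^d=\frac{r-1}2\sum_{\pm}\
\sum_{qx_1\cdots x_d\equiv\pm n\ (r)}e^{2\pi i(x_1+\cdots+x_d)/r},
$$
where the principal character contributes $(-1)^d$ on the left. By Deligne's bound \cite{De}, each inner sum on the right has modulus at most $dr^{(d-1)/2}$. So the average of $w_\chi\bar\chi(n)$ over the even primitive $\chi$ is $O(r^{-1/2})$. Averaging \eqref{voronoi} and taking $J\ge3/\eta$, we obtain
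$$
1\ll r^{-1/2}\big(\Sigma(Cr^dT^\eta)+T^{-1}\big),
$$
which proves the lemma.
\end{proof}

\begin{remark}
In particular, the signs at all but finitely many primes determine a holomorphic primitive form. This was proved in \cite{KLSW} using Ramakrishnan's theorem on the automorphy of $f_1\times f_2$, whereas the argument above needs only Rankin--Selberg theory on $GL(2)\times GL(2)$. It does not recover the statements of \cite{KLSW} and \cite{Ma} which allow an exceptional set of positive density.
\end{remark}

\section{Proof of Theorem \ref{th-ell}}

By modularity, the previous section applies to the $L$-function of $E$, with $d=2$, $M=N$, $C\asymp N$ and $b(p)=a_p/\sqrt p$, where $a_p=p+1-|E(\F_p)|$. Put $z=T^\eta$, and suppose that $a_p\ge0$ for all $p\le2C^{1/2}T^{2\eta}$ with $p\nmid N$. Proposition~\ref{pr-small} gives
\begin{equation}\label{tiny}
\sum_{\substack{p\le z\\p\nmid N}}\frac{|a_p|}{p}\le T^{o(1)} .
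\end{equation}
Thus the integers $a_p$ are almost bounded on average, and we rule this out by reducing them modulo a large prime.

We may assume that $\vartheta\ge1/2$. Let $\kappa=(1-\vartheta)/10$, and choose a prime $\ell\nmid N$ in $[z^\kappa,2z^\kappa]$. Let $F=\Q(E[\ell])$, with Galois group $\mathcal G\subset GL_2(\F_\ell)$. Call $g\in\mathcal G$ \emph{large} if $\tr g$ is not congruent to any integer of absolute value at most $\ell/4$.

\begin{lemma}\label{lm-group}
If $\ell$ is large enough, at least one tenth of the elements of $\mathcal G$ are large.
\end{lemma}

The field $F$ has degree $n_F\le\ell^4$ and is unramified outside $\ell N$. Its discriminant therefore satisfies $\log d_F\le n_F\log(n_F\ell N)$, by \cite[Prop.~6]{Se81}. Under (Z), for each conjugacy class $\mathcal C$ of $\mathcal G$ we have
$$
\sum_{\substack{p\le z\ \mathrm{unramified}\\ \mathrm{Frob}_p\in\mathcal C}}\log p
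=\frac{|\mathcal C|}{|\mathcal G|}z+O\big(z^\vartheta(\log z)(\log d_F+n_F\log z)\big).
$$
This follows from the explicit formula of Lagarias and Odlyzko \cite[Th.~7.1]{LO} exactly as in their case $\vartheta=1/2$, since the zeros $\rho$ which occur are zeros of $\zeta_F$ and so satisfy $|z^\rho|\le z^\vartheta$.

Summed over all classes, the errors are $\ll z^{\vartheta+8\kappa}(\log T)^2=o(z)$. By Lemma~\ref{lm-group}, there are thus $\gg z/\log z$ primes $p\le z$ with $p\nmid\ell N$ whose Frobenius is large. Since $\tr\mathrm{Frob}_p\equiv a_p\pmod\ell$, these primes satisfy $|a_p|>\ell/4$. The left-hand side of \eqref{tiny} is therefore $\gg z^\kappa/\log z$, which is a contradiction for large $T$. Taking $T=\max(CN,T_0(\eta,\vartheta))$ with $\eta$ small proves Theorem~\ref{th-ell}.

\begin{proof}[Proof of Lemma~\ref{lm-group}]
Since $E$ has good reduction at $\ell$, Serre's description of the inertia group at $\ell$ \cite[\S1.11]{Se72} shows that $\mathcal G$ contains a subgroup $\mathcal H$ of order $\ell-1$ of one of two types. In the ordinary case $\mathcal H=\{\operatorname{diag}(h,1):h\in\F_\ell^\times\}$ in a suitable basis $e_1,e_2$. In the supersingular case $\mathcal G$ contains a non-split Cartan subgroup, and we let $\mathcal H$ be the group of scalars. We show that on at least a quarter of the cosets $g\mathcal H$ the trace is injective. Each such coset has at least $\ell/2-2$ large elements, so this suffices.

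In the ordinary case, $\tr(g\operatorname{diag}(h,1))=g_{11}h+g_{22}$ is injective in $h$ unless $g_{11}=0$. The elements with $g_{11}=0$ are those which map the line $\langle e_1\rangle$ to $\langle e_2\rangle$. They form either the empty set or a non-trivial coset of the stabilizer of $\langle e_1\rangle$, and so make up at most half of $\mathcal G$.

In the supersingular case, the trace is injective on $g\mathcal H$ unless $\tr g=0$. Choose $h_1,\dots,h_4\in\mathcal G$ spanning the linear span of $\mathcal G$ in the matrix algebra. For every $g\in\mathcal G$ we have $\tr(gg^{-1})=2\ne0$, so $\tr(gh_i)\ne0$ for some $i$. Hence four translates of the set of elements with non-zero trace cover $\mathcal G$, and that set contains at least a quarter of $\mathcal G$.
\end{proof}

\end{document}
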